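\documentclass[11pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\Cp}{\mathrm{Cap}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\fa}{\mathfrak a}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{uncorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\begin{document}

\title[Matrix identities and radicals of bounded index]{Matrix identities and
radicals of bounded nil index in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any field of characteristic $p>0$. We prove that the Jacobson radical
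of a relatively free associative $K$-algebra of countable rank is nil of bounded
index. This settles a problem of Kemer and Tasi\'c, which Samoilov had solved for
infinite $K$ and varieties of complexity less than $p$. We also prove that every
PI-algebra over $K$ is a homomorphic image of an algebra of matrices over a
commutative ring. Finally, we show that for varieties of PI-rings each of these
two properties is equivalent to a standard identity.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

The radical of a relatively free PI-algebra of countable rank over an infinite
field $K$ was described by Amitsur \cite{amitsur}. It is a nil ideal, and it
consists of the identities of $M_n(K)$, where $n$ is the largest size of a matrix
algebra in the variety. The number $n$ is called the \emph{complexity} of the
variety. Thus every identity $f$ of $M_n(K)$ has a power $f^N$ that holds in the
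variety. The exponent $N$ given by this theorem depends on $f$.

In characteristic zero the dependence cannot be removed. A problem associated
with Kemer and Tasi\'c asks whether it can be removed in characteristic $p>0$,
that is, whether the radical is nil of bounded index. Samoilov
\cite{samoilov:radical} proved that it is when $K$ is infinite and $n<p$. To our
knowledge this is the best previous result. It includes, for infinite $K$, Riley's
conjecture that a nonmatrix identity makes the commutator ideal nil of bounded
index. Riley and Wilson \cite{riley-wilson} had earlier verified that conjecture
for group algebras and restricted enveloping algebras.

We solve the problem with no restriction on the complexity or the field.

\begin{theorem}\label{t:radical}
Over a field of characteristic $p>0$, the Jacobson radical of every relatively
free associative algebra of countable rank is nil of bounded index.
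\end{theorem}

There is a version for individual algebras. Write $I_n$ for the ideal of
polynomials that vanish on generic $n\times n$ matrices, and $I_n(R)$ for the
ideal of their values in an algebra $R$. When $K$ is infinite, $I_n$ is the ideal
of identities of $M_n(K)$. The ideal $I_1(R)$ is the commutator ideal of $R$.

\begin{theorem}\label{t:complexity}
For $n\ge1$ and an algebra $R$ over a field $K$ of characteristic $p>0$, these
conditions are equivalent\textup{:}
\begin{enumerate}
\item some polynomial identity of $R$ fails in $M_{n+1}(K)$\textup{;}
\item $I_n(R)$ is nil of bounded index\textup{;}
\item modulo a nil ideal of bounded index, $R$ is a homomorphic image of a
subalgebra of $M_n(C)$ for some commutative $K$-algebra $C$.
\end{enumerate}
\end{theorem}

Our second subject is whether the nil ideal in (iii) can be removed by enlarging
$n$. Kemer \cite{kemer:multilinear} proved that a PI-algebra of characteristic
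$p$ satisfies all \emph{multilinear} identities of some matrix algebra. In
positive characteristic the multilinear identities do not determine the others.
We show that the restriction to them is unnecessary.

\begin{theorem}\label{t:matrix}
For an algebra $R$ over a field $K$ of characteristic $p>0$, these conditions are
equivalent\textup{:}
\begin{enumerate}
\item $R$ satisfies a polynomial identity\textup{;}
\item $I_k(R)=0$ for some $k$\textup{;}
\item $R$ is a homomorphic image of a subalgebra of $M_k(C)$ for some $k$ and
some commutative $K$-algebra $C$.
\end{enumerate}
\end{theorem}

For finitely generated $R$ this is a well-known consequence of the
Razmyslov--Kemer--Braun theorem and a theorem of Lewin \cite{lewin}. The
homomorphic image in (iii) is needed even then \cite{small}. Two familiar
examples mark the other limits of these results.

\begin{example}
The algebra of polynomials without constant term in commuting variables
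$x_1,x_2,\dots$, taken modulo all $x_i^p$, is relatively free in characteristic
$p$. It is nil but not nilpotent. So the radical in Theorem~\ref{t:radical} need
not be nilpotent.
\end{example}

\begin{example}\label{e:grassmann}
Let $E$ be the Grassmann algebra over $\QQ$ on $e_1,e_2,\dots$. The standard
polynomial $s_{2n}$ lies in $I_n$, and
$s_{2n}(e_1,\dots,e_{2n})=(2n)!\,e_1\cdots e_{2n}$. A sum of $N$ such values on
disjoint sets of generators has nonzero $N$th power. Hence $I_n(E)$ is not nil of
bounded index for any $n$.
\end{example}

Over the integers, this last example is the only obstruction. Call a multilinear
identity \emph{monic} if one of its coefficients is $1$.

\begin{theorem}\label{t:rings}
For a variety $\mathcal V$ of associative rings with a monic identity, these
conditions are equivalent\textup{:}
\begin{enumerate}
\item $E\notin\mathcal V$\textup{;}
\item $\mathcal V$ satisfies a standard identity\textup{;}
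\item there is $k$ such that every ring in $\mathcal V$ is a homomorphic image of
a subring of $M_k(C)$ for some commutative ring $C$\textup{;}
\item the Jacobson radical of the free ring of countable rank in $\mathcal V$ is
nil of bounded index.
\end{enumerate}
\end{theorem}

Our way of bounding nil indices comes from Riley and Wilson
\cite[Lemma 2.2 and Theorem 1.1]{riley-wilson}, who adapted a lemma of Passman
\cite{passman}. In a commutative algebra of characteristic $p$, nilpotent
elements of bounded index generate a nil ideal of bounded index. A
Cayley--Hamilton equation carries the bound over to noncommuting elements, and
the bound survives finitely many extensions. In \cite{riley-wilson} the equation
is supplied by an abelian subgroup of finite index, or its Lie analogue. Here it
is supplied by the operators of Razmyslov \cite{razmyslov} and Zubrilin
\cite{zubrilin} on alternating polynomials. We treat these operators as a
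determinant, so that Zubkov's theorem \cite{zubkov} applies to them. The remaining
difficulty is that $I_n$ is not known to be finitely based. It is overcome in
Lemma~\ref{l:conductor}.

\section{Matrix identities}

This section contains the proof of Theorem~\ref{t:matrix} and the tools for the
other theorems. The base ring $\Phi$ is a field or $\ZZ$, and unadorned tensor
products are over $\Phi$. Algebras are associative and need not be unital, except
for commutative coefficient algebras. Let $F$ be the free nonunital algebra on a
countably infinite set $X$, and let $P=\Phi\oplus F$ be the free unital algebra.
A \emph{T-ideal} is an ideal of $F$ stable under all endomorphisms. It is
\emph{finitely based} if it is finitely generated as a T-ideal. Sums and products
of two finitely based T-ideals are finitely based. The T-ideal of identities of
$R$ is $\Id(R)$.

The \emph{Capelli ideal} $\Cp_n$ is the T-ideal generated by the polynomials
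\[
\sum_{\pi\in S_n}\sgn(\pi)\,y_{\pi(1)}u_1y_{\pi(2)}\cdots u_{n-1}y_{\pi(n)},
\]
where each $u_i$ is either $1$ or a new variable $x_i$. It is finitely based. It
contains every alternating sum $\Alt_y(w)$, over the permutations of
$y=(y_1,\dots,y_n)$, of a polynomial $w$ linear in each $y_i$. We have $\Cp_1=F$,
and Laplace expansion gives $\Cp_{k+l}\subseteq\Cp_k\Cp_l$.

We first record what is needed from the general theory.

\begin{proposition}\label{p:known}
Let $\Gamma$ be a T-ideal containing a monic multilinear polynomial.
\begin{enumerate}
\item If $\Phi$ is a field of characteristic $p>0$, then $\Gamma$ contains a
Capelli ideal.
\item If $\Phi=\QQ$ and $\Gamma\not\subseteq\Id(E)$, then $\Gamma$ contains a
Capelli ideal.
\item If $\Phi$ is a field of characteristic zero and $\Gamma$ contains a Capelli
ideal, then a T-ideal that is nil modulo $\Gamma$ is nilpotent modulo $\Gamma$.
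\item A finitely generated algebra satisfying $\Gamma$ has nil Jacobson radical.
Its primitive images are simple, unital and finitely generated as $\Phi$-modules.
\item A central simple algebra of degree $k$ satisfies $\Cp_n$ if and only if
$n>k^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (i) and (ii) are theorems of Kemer \cite{kemer:multilinear, kemer:book}; for
(ii) see also \cite[Chapter 7]{gz}. In (iii), the Capelli identities bound the
number of rows of the partitions in the cocharacter. So $\Gamma$ is the ideal of
identities of a relatively free algebra of finite rank \cite[Chapter 4]{gz}, and
the radical of that algebra is nilpotent \cite{razmyslov}. Part (iv) is the
Nullstellensatz of Amitsur and Procesi \cite{amitsur-procesi}. For (v) see
\cite[Chapter 1]{rowen}.
\end{proof}

\subsection*{Determinants}

Let $C$ be a commutative algebra. A \emph{determinant of degree $n$} from $P$ to
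$C$ is a family of maps $D\colon P\otimes B\to C\otimes B$, natural in the
commutative algebra $B$, such that
\[
D(1)=1,\qquad D(ab)=D(a)D(b),\qquad D(\beta a)=\beta^nD(a)\quad(\beta\in B).
\]
The characteristic polynomial of $a\in P\otimes B$ is
$\chi_a(\lambda)=D(\lambda-a)$. We write it as $\sum_{j=0}^n\lambda^jD_j(a)$.

\begin{theorem}[Zubkov]\label{t:zubkov}
Let $D$ be a determinant of degree $n$ from $P$ to $C$. Let $J$ be the ideal of
$P\otimes C$ generated by the coefficients of the elements
$\chi_a(a)\in P\otimes C\otimes B$, where $B$ runs over the polynomial rings over
$\Phi$ and $a\in P\otimes B$. Then $I_n\otimes1\subseteq J$.
\end{theorem}

This is the characteristic-free form of the Razmyslov--Procesi theorem. For the
universal determinant, $(P\otimes C)/J$ is the free Cayley--Hamilton algebra of
degree $n$, and the theorem holds because evaluation at generic matrices is
injective on that algebra. See \cite{zubkov} for infinite fields, and
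\cite{deconcini-procesi, procesi} for the integral version and the formulation by
determinants. The case of infinite fields implies the others. Indeed, the free
Cayley--Hamilton algebra commutes with base change and has finitely generated
multihomogeneous components. A map from a finitely generated abelian group to a
free one is injective if it becomes so over every algebraically closed field.

Our determinants will act by substitution. Let $G$ be the free nonunital algebra
on $X$ and infinitely many further variables, among them
$t,y_1,\dots,y_n,z_1,\dots,z_n$. For an ideal $\fa$ of $F$, let $\fa^*$ be the set
of elements of $G$ that are sent into $\fa$ by every homomorphism $G\to F$ fixing
$X$. Then $\fa^*$ is an ideal containing $\fa$, and it is stable under the
endomorphisms of $G$ that fix $X$. If $\fa$ contains a T-ideal, then $\fa^*$
contains the corresponding T-ideal of $G$, which we denote by the same symbol.

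Let $V\subseteq G$ consist of the polynomials linear in each of $y_1,\dots,y_n$.
For $a\in P\otimes B$ and $h\in V\otimes B$, put
\[
D(a)h=h(ay_1,\dots,ay_n),
\]
leaving the other variables fixed. If $a=\sum_w\beta_ww$, where $w$ runs over the
words in $X$ including $1$, then
\[
D(a)=\sum_\alpha\beta^\alpha T_\alpha .
\]
Here $\alpha$ runs over the multisets of $n$ words, and $T_\alpha$ is the sum of
the substitutions $y_i\mapsto w_iy_i$ over the distinct orderings
$(w_1,\dots,w_n)$ of $\alpha$. The operators $T_\alpha$ preserve $V\cap\fa^*$ and
commute with left multiplication by $P$. Also $D(a)D(b)=D(ba)$. Comparing
coefficients shows that the span of the $T_\alpha$ is closed under composition.

Let $M$ be a left $P$-submodule of $V$ stable under all $T_\alpha$. We call $M$
\emph{admissible for $\fa$} if
\begin{equation}\label{eq:adm}
D(a)D(b)h\equiv D(b)D(a)h,\qquad \sum_{j=0}^na^jD_j(a)h\equiv0
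\pmod{\fa^*\otimes B}
\end{equation}
for all $h\in M$, all polynomial rings $B$ and all $a,b\in P\otimes B$. In that
case put $\overline M=M/(M\cap\fa^*)$. The first congruence, with indeterminate
coefficients in $a$ and $b$, shows that the $T_\alpha$ generate a commutative
algebra $C$ of endomorphisms of $\overline M$. Thus $D$ is a determinant of degree
$n$ from $P$ to $C$. The second congruence and Theorem~\ref{t:zubkov} give
\begin{equation}\label{eq:kill}
\chi_a(a)\overline M=0\quad(a\in P),\qquad I_n\overline M=0.
\end{equation}

\subsection*{Capelli identities}

The two congruences in the next proof are due in substance to Razmyslov and
Zubrilin; see also \cite{bkr}. We prove them in the form that we need.

\begin{lemma}\label{l:capelli}
Let $\fa$ be an ideal of $F$ containing $\Cp_{n+1}$. There is a module $M$,
admissible for $\fa$, such that $f\,\Cp_n^3\subseteq\fa$ for every $f\in P$ with
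$f\overline M=0$.
\end{lemma}

\begin{proof}
Let $M_0$ be spanned by the elements $\Alt_y\Alt_z(w)$, where $w$ is a word in
$X$, the $y_i$ and the $z_i$ containing each $y_i$ and each $z_i$ exactly once.
Let $M=PtM_0$. Since $D(a)$ commutes with permutations of the $y_i$ and of the
$z_i$, this module is stable under the $T_\alpha$. If $f\overline M=0$, then
$ftM_0\subseteq\fa^*$. Substituting elements of $F$ for $t$, $y_i$ and $z_i$ gives
$fF\,\Cp_n^2\subseteq\fa$, and so $f\,\Cp_n^3\subseteq\fa$.

We verify \eqref{eq:adm} modulo $\Cp_{n+1}\otimes B$. This ideal has multilinear
generators, so it is stable under substitutions with coefficients in $B$.

First we claim that $h(y,z)\equiv h(z,y)$ for $h\in M$. Write
$h=\Alt_y\Alt_z(w)$, and let $Y$ and $Z$ be the two sets of variables. For an
$n$-element subset $S$ of $Y\cup Z$ put
\[
h_S=\sum_{\pi(Y)=S}\sgn(\pi)\,\pi w,
\]
where $\pi$ runs over permutations of $Y\cup Z$. Then $h_Y=h$ and
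$h_Z=(-1)^nh(z,y)$. If $Y_0$ is a proper subset of $Y$, then
$\sum_{S\supseteq Y_0}h_S$ is an alternating sum in the variables of $Y\cup Z$
outside $Y_0$. There are at least $n+1$ of these, so the sum lies in $\Cp_{n+1}$.
Inclusion and exclusion now gives
\[
h_Z=\sum_{Y_0\subseteq Y}(-1)^{|Y_0|}\sum_{S\supseteq Y_0}h_S\equiv(-1)^nh_Y,
\]
which is the claim.

Let $D'(a)$ be the substitution $z_i\mapsto az_i$. Applying the claim to $D(a)h$
and then to $h$, we get $h(ay,z)\equiv h(az,y)\equiv h(y,az)$. That is,
$D(a)h\equiv D'(a)h$. Hence
\[
D(a)D(b)h\equiv D(a)D'(b)h=D'(b)D(a)h\equiv D(b)D(a)h.
\]

For the second congruence take $h(y;t)=tg$ with $g\in M_0$, and put $c=\lambda-a$.
Define
\[
Q(t)=\sum_{i=1}^nh(cy_1,\dots,cy_{i-1},t,cy_{i+1},\dots,cy_n;\,y_i)
=\sum_{j=0}^{n-1}\lambda^jQ_j(t).
\]
The polynomial $Q(ct)$ is the sum of the images of $h(cy;t)$ under the
transpositions $(t\ y_i)$. So $h(cy;t)-Q(ct)$ is an alternating sum in
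$y_1,\dots,y_n,t$. Comparing powers of $\lambda$ gives
\[
t\,D_j(a)g\equiv Q_{j-1}(t)-Q_j(at),
\]
with $Q_{-1}=Q_n=0$. For $u\in P$, substitute $a^jut$ for $t$ and sum over $j$.
The right side telescopes, and we obtain $\sum_ja^jD_j(a)(utg)\equiv0$.
\end{proof}

The next lemma is Lewin's \cite{lewin} when $\Phi$ is a field. We include a proof,
in the manner of Bergman and Dicks \cite{bergman-dicks}, that covers $\ZZ$.

\begin{lemma}\label{l:lewin}
$I_{k+l}\subseteq I_kI_l$.
\end{lemma}

\begin{proof}
Put $A=P/I_k$ and $A'=P/I_l$, and let $W$ be the span of $X$. Both $A$ and $A'$
are free over $\Phi$, since their multihomogeneous components are finitely
generated and torsion-free. The right $P$-module $A$ has the free resolution
\[
0\to A\otimes W\otimes P\xrightarrow{\ \partial\ }A\otimes P\to A\to0,\qquad
\partial(a\otimes x\otimes b)=a\otimes xb-ax\otimes b.
\]
Define $\delta\colon P\to A\otimes W\otimes P$ on words by
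\[
\delta(x_1\cdots x_r)=\sum_ix_1\cdots x_{i-1}\otimes x_i\otimes x_{i+1}\cdots x_r.
\]
Then $\partial\delta f=1\otimes f$ for $f\in I_k$. So $\delta$ and
$f\mapsto1\otimes f$ map the sequence $0\to I_k\to P\to A\to0$ to this resolution,
inducing the identity on $A$. It follows that $\delta$ induces an injection
\[
\bar\delta\colon(I_k\cap I_l)/I_kI_l=\Tor_1^P(A,A')\longrightarrow
A\otimes W\otimes A'.
\]

Let $f\in I_{k+l}$. Evaluate $f$ at generic block upper triangular matrices with
diagonal blocks of sizes $k$ and $l$, and let $Y_x$ be the corner block assigned
to $x$. The diagonal blocks show that $f\in I_k\cap I_l$. The corner block is the
image of $\bar\delta f$ under $a\otimes x\otimes a'\mapsto aY_xa'$. This map is
injective, because all blocks have independent indeterminate entries and the
modules involved are free. Hence $\bar\delta f=0$, and $f\in I_kI_l$.
\end{proof}

\begin{proposition}\label{p:capelli}
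Every Capelli ideal contains some $I_k$.
\end{proposition}

\begin{proof}
Lemma~\ref{l:capelli} with $\fa=\Cp_{n+1}$, together with \eqref{eq:kill}, gives
$I_n\Cp_n^3\subseteq\Cp_{n+1}$. We have $I_1\subseteq\Cp_1$. If
$I_k\subseteq\Cp_n$, then Lemma~\ref{l:lewin} gives
$I_{n+3k}\subseteq I_nI_k^3\subseteq\Cp_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:matrix}]
Propositions~\ref{p:known}(i) and~\ref{p:capelli} show that (i) implies (ii). If
$I_k(R)=0$, then $R$ is an image of the algebra generated by sufficiently many
generic $k\times k$ matrices, so (iii) holds. Finally, (iii) implies that $R$
satisfies $s_{2k}$.
\end{proof}

\section{Radicals of bounded index}

We turn to Theorems~\ref{t:radical}, \ref{t:complexity} and~\ref{t:rings}, keeping
the notation above. For a T-ideal $\Gamma$, let $\sqrt\Gamma$ be the preimage in
$F$ of the Jacobson radical of $F/\Gamma$. In this section a \emph{simple algebra}
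is always unital and finitely generated as a $\Phi$-module. When $\Phi=\ZZ$, let
$I_{k,p}$ be the preimage in $F$ of the ideal $I_k$ formed over $\FF_p$. We need
Amitsur's description of the radical in a form that allows finite fields and
$\ZZ$.

\begin{proposition}\label{p:radical}
Let $\Gamma$ be a T-ideal containing a monic multilinear polynomial. Then
$\sqrt\Gamma/\Gamma$ is nil, and $\sqrt\Gamma$ is the intersection of the ideals
$\Id(S)$ over the simple algebras $S$ satisfying $\Gamma$. Moreover,
$\sqrt\Gamma$ is a finite, possibly empty, intersection of T-ideals of these
types\textup{:}
\begin{enumerate}
\item $I_k$\textup{;}
\item $I_{k,p}$, when $\Phi=\ZZ$\textup{;}
\item $\Id(M_k(L))$ with $L$ a finite field, when $\Phi$ is finite or $\ZZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Delta$ be the intersection of the $\Id(S)$. Any assignment of values in $S$
to finitely many variables extends to a surjection $F/\Gamma\to S$, so
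$\sqrt\Gamma\subseteq\Delta$. Conversely, let $f\in\Delta$. By
Proposition~\ref{p:known}(iv), the image of $f$ lies in the radical of the
subalgebra of $F/\Gamma$ generated by its variables, and is nilpotent. So
$\Delta/\Gamma$ is a nil ideal, and $\Delta=\sqrt\Gamma$.

The degrees of the algebras $S$ over their centres are bounded, so we may
consider one degree $k$ at a time. If $\Phi$ is an infinite field, then
$\Id(S)=I_k$. Otherwise $S=M_k(L)$ with $L$ finite. If these fields $L$ have
infinitely many characteristics, the intersection for this $k$ is $I_k$. If not,
consider one characteristic $p$ at a time. Either finitely many $L$ occur, or
arbitrarily large ones do. In the latter case the intersection is $I_k$ for finite
$\Phi$, and $I_{k,p}$ for $\Phi=\ZZ$.
\end{proof}

For T-ideals $\Delta$ and $\Gamma$, write $\Delta\preceq\Gamma$ if there is $N$
such that $f^N\in\Gamma$ for all $f\in\Delta$. This relation is transitive. Our
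aim is to prove that $\sqrt\Gamma\preceq\Gamma$.

\subsection*{Finitely based ideals}

The following proposition takes the place of \cite[Lemma 2.2]{riley-wilson}. A
theorem of this kind was proved by Samoilov \cite{samoilov:levitzki}.

\begin{proposition}\label{p:span}
Let $R$ be an algebra over a field of characteristic $p>0$ satisfying
$\Cp_{n+1}$, and let $q$ be a power of $p$. Suppose that $U\subseteq R$ is closed
under multiplication and that $u^q=0$ for all $u\in U$. Then the span of $U$ is
nil of index at most $N_n$, where $N_0=1$ and $N_n=nq+3N_{n-1}$.
\end{proposition}

\begin{proof}
An element of the span lies in the algebra generated by finitely many members of
$U$. So we may assume that $R=F/\fa$ with $\Cp_{n+1}\subseteq\fa$. Replace $U$ by
the set of scalar multiples of its preimage in $F$. Let $A$ be the span of $U$,
and let $f\in A$. The case $n=0$ is trivial. For $n\ge1$, induction gives
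$f^{N_{n-1}}\in\fa+\Cp_n$. It therefore suffices to show that
$f^{nq}\Cp_n^3\subseteq\fa$.

Take $M$ from Lemma~\ref{l:capelli}, with its commutative algebra $C$, and let $s$
be an indeterminate. For $u\in U$ and $j\ge1$ we have
\[
D(1-s^ju)^q=D(1-s^{jq}u^q)=1\quad\text{in }C[s],
\]
because $u^q\in\fa^*$. Suppose that $v\in1+s^jA[s]$, and write its coefficient of
$s^j$ as $u_1+\dots+u_r$ with $u_i\in U$. Then
$v'=v(1-s^ju_1)\cdots(1-s^ju_r)$ lies in $1+s^{j+1}A[s]$, and $D(v')^q=D(v)^q$.
Starting from $v=1-sf$, we find that $D(1-sf)^q\equiv1$ modulo every power of $s$.
Hence $D(1-sf)^q=1$, which by homogeneity means that
$\chi_f(\lambda)^q=\lambda^{nq}$. Now \eqref{eq:kill} gives
$f^{nq}\overline M=0$, and Lemma~\ref{l:capelli} finishes the proof.
\end{proof}

\begin{lemma}\label{l:fb}
Let $\Gamma$ be a T-ideal containing a Capelli ideal. If $\Delta$ is a finitely
based T-ideal that is nil modulo $\Gamma$, then $\Delta\preceq\Gamma$.
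\end{lemma}

\begin{proof}
Suppose first that $\Phi$ is a field of characteristic $p$. Let $h_1,\dots,h_m$
generate $\Delta$, and let $x$ be a new variable. Choose $N$ so that all $h_i^N$
and $(h_ix)^N$ lie in $\Gamma$. Let $U$ consist of the elements $bvb'$, where $v$
is a value of some $h_i$ in $F$ and $b,b'\in F\cup\{1\}$. Then $U$ spans $\Delta$
and is closed under multiplication. Also
$(bvb')^{N+1}=b(vb'b)^Nvb'\in\Gamma$. So Proposition~\ref{p:span} applies to the
image of $U$ in $F/\Gamma$.

For a field of characteristic zero, use Proposition~\ref{p:known}(iii).

Now let $\Phi=\ZZ$. The rational spans of $\Gamma$ and $\Delta$ are T-ideals over
$\QQ$, so $\Delta^r\subseteq\QQ\Gamma$ for some $r$. Since $\Delta^r$ is finitely
based, $e\Delta^r\subseteq\Gamma$ for some integer $e\ge1$. The first case gives
$\Delta\preceq\Gamma+pF$ for every prime $p$. Multiplying over the prime factors
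of $e$, with multiplicity, we obtain $N$ such that $f^N\in\Gamma+eF$ for all
$f\in\Delta$. Then $f^{r+N}\in\Gamma$.
\end{proof}

\subsection*{The identities of generic matrices}

The next lemma shows that finitely many identities of $n\times n$ matrices imply
all the others, after multiplication by one fixed nonidentity.

\begin{lemma}\label{l:conductor}
For each $n\ge1$ there are a finitely based T-ideal $\Delta\subseteq I_n$ and a
T-ideal $H\not\subseteq I_n$ such that $I_nH\subseteq\Delta$.
\end{lemma}

\begin{proof}
For $n\times n$ matrices $y_1,\dots,y_n$, let $\mu(y)$ be the coefficient of
$\xi_1\cdots\xi_n$ in $\det(\xi_1y_1+\dots+\xi_ny_n)$. This function is
multilinear, and
\[
\mu(ay_1,\dots,ay_n)=\det(a)\,\mu(y),\qquad \mu(e_{11},\dots,e_{nn})=1.
\]
We first express a nonzero multiple of $\mu$ as a polynomial. By Posner's theorem,
the ring $Q$ of central quotients of the generic matrix algebra $P/I_n$ is central
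simple of degree $n$ over a field $L$. On $Q$ the determinant is the reduced norm.
So $\mu$ restricts to an $L$-multilinear form on $Q$, and is a sum of products
$\varphi_1(y_1)\cdots\varphi_n(y_n)$ of $L$-linear forms. Every $L$-linear map
$Q\to Q$ has the shape $y\mapsto\sum_ia_iyb_i$ with $a_i,b_i\in Q$. Clearing
central denominators, we obtain a polynomial $g(x';y)$, linear in each $y_i$, such
that
\[
g(x';y)=\zeta(x')\,\mu(y).
\]
Here $x'$ is a finite list of generic matrices and $\zeta(x')$ is a nonzero
scalar. The equation holds for $y_i\in Q$. It extends by multilinearity to generic
matrices $y_i$, since $Q$ spans the full matrix algebra after extension of
scalars.

Regard $g$ as an element of $V$, with the variables $x'$ chosen outside $X$. Then
$g\notin I_n$, and
\begin{equation}\label{eq:det}
D(a)g=\det(a)\,g\quad\text{on $n\times n$ matrices.}
\end{equation}
Let $M=\sum_\alpha P\,T_\alpha g$. It contains $g=D(1)g$ and is stable under the
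$T_\alpha$. It is admissible for a T-ideal $\Delta$ provided that $\Delta$
contains all coefficients of the expressions
\begin{equation}\label{eq:finite}
\bigl(D(a)D(b)-D(b)D(a)\bigr)D(c)g,\qquad \sum_{j=0}^na^ju\,D_j(a)D(c)g,
\end{equation}
where $u$ is a word in $X$, and $a,b,c$ are linear combinations of words in $X$
with independent indeterminate coefficients. All these coefficients lie in $I_n$,
by \eqref{eq:det} and the Cayley--Hamilton theorem.

Each expression in \eqref{eq:finite} is homogeneous of degree $n$ in each of
$a,b,c$ that occurs in it. A single coefficient therefore involves at most $n$
words from each of them. It is thus a substitution instance of a coefficient
arising when each of $a,b,c$ has the form $\xi_0+\xi_1x_1+\dots+\xi_nx_n$, on
disjoint sets of variables and indeterminates, and $u$ is $1$ or a further
variable. There are finitely many such coefficients. Let $\Delta$ be the T-ideal
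that they generate.

Then $\Delta\subseteq I_n$, and $M$ is admissible for $\Delta$. By
\eqref{eq:kill}, $fg\in\Delta^*$ for every $f\in I_n$ in the variables $X$. No
variable of $g$ belongs to $X$, so $fv\in\Delta$ for every value $v$ of $g$ in
$F$. As $I_n$ and $\Delta$ are ideals, we may take $H$ to be the T-ideal generated
by $g$.
\end{proof}

Call a T-ideal $I$ \emph{almost finitely based} if $I\preceq\Delta$ for some
finitely based T-ideal $\Delta\subseteq I$.

\begin{proposition}\label{p:main}
If a T-ideal $\Gamma$ contains a Capelli ideal, then $\sqrt\Gamma$ is almost
finitely based and $\sqrt\Gamma\preceq\Gamma$.
\end{proposition}

\begin{proof}
If $I\preceq\Delta\subseteq I$ and $I'\preceq\Delta'\subseteq I'$, then
$I\cap I'\preceq\Delta\Delta'\subseteq I\cap I'$. So finite intersections of
almost finitely based T-ideals are almost finitely based. With Lemma~\ref{l:fb}
and transitivity, this gives the following reduction.
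\begin{itemize}
\item[$(*)$] The proposition holds for $\Gamma$ if every term of a decomposition
of $\sqrt\Gamma$ as in Proposition~\ref{p:radical} is almost finitely based.
\end{itemize}
We check the three types of term, treating all fields $\Phi$ before $\ZZ$.

Consider type (iii), and put $S=M_k(L)$. Being finite, $S$ satisfies an identity
$x^a-x^b$ with $1\le a<b$. Only finitely many simple algebras satisfy both this
identity and $\Cp_{k^2+1}$. For each of them that does not satisfy $\Id(S)$,
choose an identity of $S$ that fails in it. Let $\Delta$ be generated by the
chosen identities, $x^a-x^b$ and $\Cp_{k^2+1}$. By Proposition~\ref{p:radical},
each $f\in\Id(S)$ is nilpotent modulo $\Delta$. Since
$f^a\equiv f^{a+j(b-a)}$ for all $j\ge0$, we get $f^a\in\Delta$.

Type (ii) follows from type (i) over $\FF_p$, by lifting the finitely many
generators and adjoining $px$.

For type (i), assume that $I_k$ is almost finitely based for $1\le k<n$. Take
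$\Delta$ and $H$ from Lemma~\ref{l:conductor}. We may enlarge $\Delta$ so that it
contains $\Cp_{n^2+1}$. Put $\Sigma=\Delta+H$. Since $\Sigma\not\subseteq I_n$,
any term $I_k$ in a decomposition of $\sqrt\Sigma$ has $k<n$. So $(*)$ gives
$\sqrt\Sigma\preceq\Sigma$. On the other hand, a simple algebra satisfying
$\Sigma$ has degree at most $n$ by Proposition~\ref{p:known}(v), whence
$I_n\subseteq\sqrt\Sigma$. Thus there is $N$ such that $f^N\in\Delta+H$ for all
$f\in I_n$. It follows that
\[
f^{N+1}\in\Delta+I_nH=\Delta,
\]
and $I_n$ is almost finitely based.
\end{proof}

\subsection*{Algebras of positive characteristic}

Here $\Phi=K$ is a field of characteristic $p>0$.

\begin{proof}[Proof of Theorem~\ref{t:radical}]
Write the algebra as $F/\Gamma$. If $\Gamma=0$, its radical is zero. Otherwise
apply Propositions~\ref{p:known}(i) and~\ref{p:main}. The unital algebra
$P/\Gamma$ has the same radical.
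\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:complexity}]
Assume (i), and put $\Gamma=\Id(R)$. Every identity of a simple algebra of degree
$k$ holds in $M_k(K)$. So the simple algebras satisfying $\Gamma$ have degree at
most $n$, and $I_n\subseteq\sqrt\Gamma\preceq\Gamma$. Each element of $I_n(R)$ is
a value of a single polynomial in $I_n$, so (ii) holds.

If (ii) holds, then $R/I_n(R)$ is an image of an algebra of generic $n\times n$
matrices, which gives (iii). If (iii) holds, then $R$ satisfies $(s_{2n}x)^N$ for
some $N$, where $x$ is a new variable. This identity fails in $M_{n+1}(K)$, since
$s_{2n}$ takes a nonzero value there and some right multiple of that value is a
nonzero idempotent.
\end{proof}

T-ideals in characteristic $p$ need not be finitely based, as Belov \cite{belov},
Grishin and Shchigolev showed. They are so up to a fixed power.

\begin{uncorollary}
Every T-ideal over $K$ is almost finitely based.
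\end{uncorollary}

\begin{proof}
Let $\Gamma\ne0$. Choose $\Delta\subseteq\sqrt\Gamma$, generated by
$h_1,\dots,h_m$, with $\sqrt\Gamma\preceq\Delta$. Let $\Gamma_0\subseteq\Gamma$ be
generated by a Capelli ideal and suitable powers $(h_ix)^N$, with $x$ a new
variable. In a simple algebra satisfying $\Gamma_0$, each value of $h_i$ generates
a nil right ideal and so vanishes. Hence
$\Gamma\preceq\Delta\subseteq\sqrt{\Gamma_0}\preceq\Gamma_0$.
\end{proof}

\begin{uncorollary}
Suppose that the $K$-algebras $R$ and $S$ satisfy identities that fail in
$M_{m+1}(K)$ and $M_{n+1}(K)$ respectively, where $m,n\ge1$. Then $R\otimes S$
satisfies an identity that fails in $M_{mn+1}(K)$.
\end{uncorollary}

\begin{proof}
By Regev's theorem \cite{regev} and Proposition~\ref{p:known}(i), $R\otimes S$
satisfies a Capelli ideal. The pure tensors in $I_m(R)\otimes S$ are closed under
multiplication, and are nilpotent of bounded index by Theorem~\ref{t:complexity}.
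By Proposition~\ref{p:span} this ideal is nil of bounded index. The same is true
of $R\otimes I_n(S)$, and hence of the sum of the two ideals. The quotient by the
sum is an image of a subalgebra of
$M_m(C)\otimes M_n(C')=M_{mn}(C\otimes C')$ for suitable commutative $C$ and $C'$.
Now apply Theorem~\ref{t:complexity} again.
\end{proof}

\subsection*{Rings}

\begin{proof}[Proof of Theorem~\ref{t:rings}]
Let $\Phi=\ZZ$, and let $\Gamma$ be the T-ideal of $\mathcal V$. Assume (i). By
Proposition~\ref{p:known}(ii), $e\,\Cp_k\subseteq\Gamma$ for some positive
integers $e$ and $k$. By Proposition~\ref{p:known}(i), $\Gamma+pF$ contains a
Capelli ideal for each prime $p$. Taking the product over the prime factors of
$e$, with multiplicity, gives $\Cp_l\subseteq\Gamma+eF$ for some $l$. Therefore
\[
\Cp_{k+l}\subseteq\Cp_k\Cp_l\subseteq\Gamma.
\]
Now (iii) follows from Proposition~\ref{p:capelli}, and (iv) from
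Proposition~\ref{p:main}.

The Amitsur--Levitzki theorem shows that (iii) implies (ii). Since $E$ satisfies
no standard identity, (ii) implies (i). Finally, assume (iv). By
Proposition~\ref{p:radical}, $I_n\subseteq\sqrt\Gamma$ for large $n$. So $I_n(R)$
is nil of bounded index for every $R\in\mathcal V$, and Example~\ref{e:grassmann}
gives (i).
\end{proof}

\section{Further comments}

We have not tried to obtain good bounds. The proof of
Proposition~\ref{p:capelli} gives $I_k\subseteq\Cp_n$ with $k\le3^n$ over every
field and over $\ZZ$. It would be interesting to know whether $k$ can be taken
polynomial in $n$.

Our results do not decide whether $I_n$ is finitely based in characteristic $p$.
Lemma~\ref{l:conductor} and Proposition~\ref{p:main} do restrict any failure.
Modulo finitely many of its members, $I_n$ is nil of bounded index and is
annihilated by a T-ideal that does not vanish on $n\times n$ generic matrices.

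\begin{thebibliography}{BKR16}

\bibitem[Ami55]{amitsur}
S.~A. Amitsur, \emph{The T-ideals of the free ring}, J. London Math. Soc.
\textbf{30} (1955).

\bibitem[AP66]{amitsur-procesi}
S.~A. Amitsur and C. Procesi, \emph{Jacobson-rings and Hilbert algebras with
polynomial identities}, Ann. Mat. Pura Appl. \textbf{71} (1966).

\bibitem[Bel00]{belov}
A.~Ya. Belov, \emph{Counterexamples to the Specht problem}, Sb. Math.
\textbf{191} (2000).

\bibitem[BD75]{bergman-dicks}
G.~M. Bergman and W. Dicks, \emph{On universal derivations}, J. Algebra
\textbf{36} (1975).

\bibitem[DP17]{deconcini-procesi}
C. De Concini and C. Procesi, \emph{The invariant theory of matrices}, University
Lecture Series 69, Amer. Math. Soc., 2017.

\bibitem[GZ05]{gz}
A. Giambruno and M. Zaicev, \emph{Polynomial identities and asymptotic methods},
Math. Surveys and Monographs 122, Amer. Math. Soc., 2005.

\bibitem[KKR16]{bkr}
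A. Kanel-Belov, Y. Karasik and L.~H. Rowen, \emph{Computational aspects of
polynomial identities, Vol.~I: Kemer's theorems}, 2nd ed., CRC Press, 2016.

\bibitem[Kem91]{kemer:book}
A.~R. Kemer, \emph{Ideals of identities of associative algebras}, Transl. Math.
Monographs 87, Amer. Math. Soc., 1991.

\bibitem[Kem95]{kemer:multilinear}
A.~R. Kemer, \emph{Multilinear identities of the algebras over a field of
characteristic $p$}, Internat. J. Algebra Comput. \textbf{5} (1995).

\bibitem[Lew74]{lewin}
J. Lewin, \emph{A matrix representation for associative algebras. I}, Trans.
Amer. Math. Soc. \textbf{188} (1974).

\bibitem[Pas97]{passman}
D.~S. Passman, \emph{Group algebras whose units satisfy a group identity. II},
Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem[Pro21]{procesi}
C. Procesi, \emph{Norms and Cayley--Hamilton algebras}, Rend. Lincei Mat. Appl.
\textbf{32} (2021).

\bibitem[Raz74]{razmyslov}
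Yu.~P. Razmyslov, \emph{The Jacobson radical in PI-algebras}, Algebra and Logic
\textbf{13} (1974).

\bibitem[Reg72]{regev}
A. Regev, \emph{Existence of identities in $A\otimes B$}, Israel J. Math.
\textbf{11} (1972).

\bibitem[RW98]{riley-wilson}
D.~M. Riley and M.~C. Wilson, \emph{Group algebras and enveloping algebras with
nonmatrix and semigroup identities}, arXiv:math/9802043.

\bibitem[Row80]{rowen}
L.~H. Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem[Sam08]{samoilov:radical}
L.~M. Samoilov, \emph{On the radical of a relatively free associative algebra over
fields of positive characteristic}, Sb. Math. \textbf{199} (2008).

\bibitem[Sam09]{samoilov:levitzki}
L.~M. Samoilov, \emph{An analog of the Levitzki theorem for infinitely generated
associative algebras}, Math. Notes \textbf{86} (2009).

\bibitem[Sma71]{small}
L.~W. Small, \emph{An example in P.I. rings}, J. Algebra \textbf{17} (1971).

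\bibitem[Zbk96]{zubkov}
A.~N. Zubkov, \emph{On a generalization of the Razmyslov--Procesi theorem},
Algebra and Logic \textbf{35} (1996).

\bibitem[Zbr95]{zubrilin}
K.~A. Zubrilin, \emph{Algebras satisfying Capelli identities}, Sb. Math.
\textbf{186} (1995).

\end{thebibliography}

\end{document}
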